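# Insulating Phase at Arbitrarily Weak Disorder in the Three-Dimensional Attractive Hubbard Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the disordered three-dimensional Hubbard model is an insulator at any nonzero disorder strength $W$ once the attraction $|U|$ is large enough. It suffices that $W$ exceed $t^2/(t+|U|)$ by a polylogarithmic factor in $|U|/t$. At every chemical potential, and uniformly down to zero temperature, pair and density correlations then decay exponentially and the superfluid stiffness is exponentially small in the system size $L$. Charge added to the ground state occupies $O(\ln^6L)$ sites. The proof uses a decoupling inequality derived from the Lee–Yang property.

PACS numbers: 71.30.+h, 74.20.-z, 71.10.Fd

The theory of disordered superconductors starts from two results of Anderson: strong disorder localizes independent particles [1], and weak disorder leaves BCS pairing intact [2]. Neither covers strong attraction. Srinivasan, Benenti and Shepelyansky [3] studied that regime by quantum Monte Carlo on lattices of up to $6^3$ sites. At quarter filling and $U=-4t$ they found that pairs localize at $W_c\approx6t$, far below the one-particle threshold $16.5t$, and they attributed the reduction to a doubling of the mass. For a single tightly bound pair, Stellin and Orso later obtained $W_c\approx16t^2/|U|$ from numerics and an effective one-particle model [4]. At finite density an insulator of localized pairs, or Bose glass, is expected on physical grounds [5]. To our knowledge its existence in this model has not been proved.

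The closest rigorous localization results concern a fixed number of particles [6], chains [7], the Hartree–Fock approximation [8], and ferromagnetic Ising and rotator models [9]. Our starting point is the Lee–Yang theorem for fermions of Rayudu, Misawa, Zhao and Takahashi [10]. Mishra and Senthilkumar [11] used a related stability property, with fields applied on the walls of boxes, in proving pair long-range order for the clean half-filled model at strong coupling. Here the Lee–Yang property yields two estimates at zero field: an inequality of Simon–Lieb type [12], and a bound on the neutral gap by the charge gap. Together they permit a multiscale analysis with fractional moments, in the spirit of Refs. [13], for the many-body ground state.

Let $V$ be any subset of a periodic cubic lattice of side $L\ge3$, and let $|x-y|$ be the graph distance on that lattice. The Hamiltonian is

$$
H_V=-t\sum_{\langle xy\rangle\sigma}c^\dagger_{x\sigma}c_{y\sigma}+\sum_x(\epsilon_x-\mu)n_x+U\sum_xn_{x\uparrow}n_{x\downarrow}. \tag{1}
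$$

The first sum runs over ordered pairs of neighbors in $V$, $n_x=n_{x\uparrow}+n_{x\downarrow}$, $t>0$ and $U\le0$. The $\epsilon_x$ are independent and uniform in $[-W/2,W/2]$. We write $\mathbb P,\mathbb E$ for the disorder probability and average, and $\langle A;A'\rangle=\langle AA'\rangle-\langle A\rangle\langle A'\rangle$. A degenerate ground state is understood as the equal-weight mixture.

We use three measures of localization. The first is the pair correlation. With $\Delta_x=c_{x\downarrow}c_{x\uparrow}$ and $\phi_x=\Delta_x+\Delta_x^\dagger$, set

$$
G_\beta(\tau)=\frac{{\rm Tr}\,e^{-(\beta-\tau)H_V}\phi_xe^{-\tau H_V}\phi_y}{{\rm Tr}\,e^{-\beta H_V}},\qquad
g_V(x,y)=\sup_{\beta>0}\ \sup_{0\le\tau\le\beta}|G_\beta(\tau)| .
$$

Hölder's inequality gives $g_V\le1$, and $G_\beta(0)=2\langle\Delta_x^\dagger\Delta_y\rangle$ for $x\ne y$.

The second is the stiffness $F''(0)$, where $F(\theta)$ is the free energy of the whole lattice with boundary twist $\theta$ in one direction.

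The third is the inverse participation ratio

$$
\xi=\Big(\sum_x\delta\rho(x)\Big)^2\Big/\sum_x\delta\rho(x)^2,\qquad \delta\rho(x)=\rho(x,N')-\rho(x,N),
$$

where $\rho(x,N)$ is the density in the $N$-particle ground state. For $N'=N+2$ this is the quantity computed in Ref. [3].

**Theorem.** *Put $J=t^2/(t+|U|)$ and $K=3+|U|/t$. There is an absolute constant $C$ such that, if*

$$
W\ge C\,J\,(\ln K)^{57}, \tag{2}
$$

*the following hold, with constants $c,C'>0$ depending only on $U/t$ and $W/t$.*

*(a) For every $\mu$, $V$, $x\in V$ and $r\ge2$, with probability at least $1-C'e^{-cr/\ln^2r}$,*

$$
g_V(x,y)\le e^{-|x-y|/8}\quad\text{for all }y\in V\text{ with }|x-y|\ge r .
$$

*The same bound holds for $|\langle n_x;n_y\rangle|$ at all temperatures.*

*(b) For every $\mu$, with probability at least $1-C'e^{-cL/\ln^2L}$, one has $|F''(0)|\le te^{-L/50}$ at all temperatures.*

*(c) For large $L$, with probability at least $1-1/L$, there are particle numbers $0=N_0<N_1<\dots<N_M=2L^3$ such that any two consecutive ones satisfy*

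$$
\xi\le C'\ln^6L,\qquad N_{j+1}-N_j\le C'\ln^6L .
$$

*The list contains every $N$ that is the ground-state particle number on a $\mu$ interval longer than $WL^{-8}$.*

The right side of (2) tends to zero as $|U|\to\infty$, so every $W>0$ is covered. The proof uses four lemmas and an induction over length scales.

We first put the Lee–Yang property in the form we need. Define

$$
X_{xy}=\sum_\sigma c^\dagger_{x\sigma}c_{y\sigma}-\delta_{xy},\qquad D_{xy}=\Delta^\dagger_x+\Delta_y,\qquad A^\pm_{xy}=D_{xy}\pm iX_{xy}.
$$

Let $\mathcal A$ be the set of combinations of the $A^\pm_{xy}$ with nonnegative coefficients. It contains $\phi_x=D_{xx}$. Call $Q$ *admissible* if

$$
Q={\rm const}+\sum_jp_jA_j+\sum_xu_x\phi_x^2,\qquad A_j\in\mathcal A,\quad{\rm Re}\,p_j\ge0,\quad u_x\ge0 .
$$

The identity

$$
zD_{xy}+\lambda X_{xy}=\tfrac12(z-i\lambda)A^+_{xy}+\tfrac12(z+i\lambda)A^-_{xy} \tag{3}
$$

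shows that its left side is admissible when ${\rm Re}\,z\ge|{\rm Im}\,\lambda|$. In particular, all real multiples of $X_{xy}$ are admissible. Since $2n_{x\uparrow}n_{x\downarrow}=\phi_x^2+X_{xx}$ and $U\le0$, so is $-H_V$.

Consider $Z={\rm Tr}\,e^{Q_1}\cdots e^{Q_n}$ with admissible $Q_i$, and mark two positions in the product. If $Z\ne0$, let $\langle A\rangle$, $\langle A'\rangle$ and $\langle AA'\rangle$ be the traces with $A$ inserted at the first position, $A'$ at the second, or both, divided by $Z$.

**Lemma 1.** *If the $p_j$ depend holomorphically on parameters in a connected domain, then $Z$ vanishes there either identically or nowhere. Whenever $Z\ne0$, all $A,A'\in\mathcal A$ satisfy*

$$
{\rm Re}\langle A\rangle\ge0,\qquad\Big({\rm Im}\sqrt{\langle A;A'\rangle}\Big)^2\le{\rm Re}\langle A\rangle\,{\rm Re}\langle A'\rangle . \tag{4}
$$

The first assertion is a variant of the theorem of Ref. [10]. We prove it with the indefinite quadratic form of Refs. [10,14] and the differential operators of Lieb and Sokal [15].

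*Proof.* We claim that $f={\rm Tr}\prod_j(1+p_jA_j)$ is nonzero when all ${\rm Re}\,p_j>0$.

Suppose first that each $A_j$ is one of the $A^\pm_{xy}$. Let $\psi=(c_\uparrow,c^\dagger_\downarrow)$ be the Nambu spinor and $\eta$ the matrix exchanging its two blocks. With $w=(e_y,\pm ie_x)$, where $e_x$ is the unit vector at $x$,

$$
A^\pm_{xy}=(c_{y\downarrow}\pm ic^\dagger_{x\uparrow})(c_{y\uparrow}\mp ic^\dagger_{x\downarrow})=\psi^\dagger\eta ww^\dagger\psi,\qquad w^\dagger\eta w=0 .
$$

Both $A^\pm_{xy}$ and $\eta ww^\dagger$ have square zero. Hence $1+p_jA_j=e^{p_jA_j}$, and the free-fermion trace formula gives

$$
f=\det\Big[1+\prod_j(1+p_j\eta w_jw_j^\dagger)\Big].
$$

Applying the $j$th factor to a vector $v$ increases $v^\dagger\eta v$ by $2\,{\rm Re}\,p_j\,|w_j^\dagger v|^2$. If the product sends $v$ to $-v$, all these increments vanish. Every factor then fixes $v$, so $v=0$. Thus $f\ne0$.

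A polynomial with this nonvanishing property has ${\rm Re}(\partial_jf/f)\ge0$, as one sees by factoring it in $p_j$. The property is therefore preserved by the operator $1+p\sum_ja_j\partial_j$ when $a_j\ge0$ and ${\rm Re}\,p>0$. Apply this operator to a block of consecutive factors and send their variables to zero. The block becomes $1+p\sum_ja_jA_j$. The resulting polynomial is nonzero at the origin, so Hurwitz's theorem proves the claim for all $A_j\in\mathcal A$.

Since $1+u\phi_x^2=(1+i\sqrt u\,\phi_x)(1-i\sqrt u\,\phi_x)$, the Trotter formula expresses each $e^{Q_i}$, up to a nonzero constant, as a limit of such products. Hurwitz's theorem gives the first assertion. If $Z\ne0$, it also gives

$$
1+p\langle A\rangle+q\langle A'\rangle+pq\langle AA'\rangle\ne0\qquad({\rm Re}\,p,\ {\rm Re}\,q>0).
$$

Taking $A'=0$ yields ${\rm Re}\langle A\rangle\ge0$. In general, write $-\langle A;A'\rangle=\omega^2$ with ${\rm Re}\,\omega\ge0$. The last display says that

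$$
(p^{-1}+\langle A\rangle)(q^{-1}+\langle A'\rangle)\ne\omega^2 .
$$

If (4) failed, some $s>0$ would satisfy $s\,{\rm Re}\,\omega>{\rm Re}\langle A\rangle$ and $s^{-1}{\rm Re}\,\omega>{\rm Re}\langle A'\rangle$. The choice $p^{-1}=s\omega-\langle A\rangle$, $q^{-1}=\omega/s-\langle A'\rangle$ gives a contradiction. ∎

Suppose all $Q_i$ are real matrices that conserve particle number. Then ${\rm Re}\langle A\rangle=0$, so (4) forces $\langle A;A'\rangle\ge0$. In particular $G_\beta(\tau)\ge0$. Taking $A=A^+_{uv}$ and $A'=A^\pm_{xy}$ gives

$$
|\langle X_{uv};X_{xy}\rangle|\le\langle D_{uv}D_{xy}\rangle . \tag{5}
$$

Thus pair correlations dominate density and current correlations. Lemma 2.3 of Ref. [11] is an inequality of the same kind.

The central step controls the effect of cutting bonds. Choose $b\ge1$ bonds and multiply their hopping by $\lambda$, obtaining $H_\lambda$. Let $\Phi$ be the sum of $\phi_u+\phi_v$ over these bonds $\{u,v\}$. Fix $x,y,\beta,\tau$, let $S_\lambda$ be $G_\beta(\tau)$ computed with $H_\lambda$, and put

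$$
\chi_\lambda(x)=t\int_0^\beta\langle\Phi(\tau')\phi_x\rangle_\lambda\,d\tau',\qquad\kappa=3(1+64\beta^2t^2b^2),
$$

where $\Phi(\tau')=e^{\tau'H_\lambda}\Phi e^{-\tau'H_\lambda}$.

**Lemma 2.** *One has*

$$
\big|\sqrt{S_1}-\sqrt{S_0}\big|\le\kappa\sqrt{\chi_0(x)\chi_0(y)},\qquad|\langle n_x\rangle_1-\langle n_x\rangle_0|\le\kappa\chi_0(x). \tag{6}
$$

*Proof.* Consider $H_\lambda-zt\Phi$ for complex $z,\lambda$. By (3), its negative is admissible when ${\rm Re}\,z\ge|{\rm Im}\,\lambda|$. Its partition function $Z(z,\lambda)$ is positive at real points, and hence nonzero for ${\rm Re}\,z>|{\rm Im}\,\lambda|$. By gauge symmetry, $Z$ and $\langle\phi_x(\tau);\phi_y\rangle$ are even in $z$, and $m(z,\lambda)=\langle\phi_x\rangle$ is odd.

For real $\lambda$, evaluate (4) at the point $(h,\lambda+ih)$ and let $h\downarrow0$. At this point

$$
\langle\phi_x\rangle=h\chi_\lambda(x)+O(h^2),\qquad\langle\phi_x(\tau);\phi_y\rangle=S_\lambda+ih\,\partial_\lambda S_\lambda+O(h^2).
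$$

Wherever $S_\lambda>0$, we obtain

$$
\big|\partial_\lambda\sqrt{S_\lambda}\big|\le\sqrt{\chi_\lambda(x)\chi_\lambda(y)} . \tag{7}
$$

Since $S_\lambda$ is analytic, it vanishes either identically or at isolated points, so (7) can be integrated. Summing (5) over the chosen bonds gives $|\partial_\lambda\langle n_x\rangle_\lambda|\le\chi_\lambda(x)$. It remains to show that $\chi_\lambda\le\kappa\chi_0$ for $0\le\lambda\le1$.

As $\|\Phi\|\le2b$, the Dyson series and Hölder's inequality give

$$
|Z(z,\lambda)/Z(0,\lambda)-1|\le e^{2\beta tb|z|}-1 .
$$

Hence $Z\ne0$ for $|z|\le z_0=1/(4\beta tb)$. The function $m(\cdot,\lambda)$ is meromorphic, odd and real on the real axis. By (4), its real part is nonnegative for ${\rm Re}\,z>0$. The Herglotz representation of such a function [16] is

$$
\frac{m(z,\lambda)}z=a+\sum_j\frac{a_j}{z^2+r_j^2},\qquad a,a_j\ge0,
$$

and here all $r_j\ge z_0$. The value at $z=0$ is $\chi_\lambda(x)$, so

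$$
\tfrac12m(2,\lambda)\le\chi_\lambda(x)\le\tfrac12(1+4/z_0^2)\,m(2,\lambda).
$$

Finally, ${\rm Re}\,m(2,\lambda)$ is nonnegative and harmonic in the disk $|\lambda|<2$. Harnack's inequality gives $m(2,\lambda)\le3m(2,0)$ for $0\le\lambda\le1$. Therefore $\chi_\lambda\le3(1+4/z_0^2)\chi_0=\kappa\chi_0$. ∎

The right sides of (6) involve only the cut system, and $\kappa$ is polynomial in $\beta$. To reach zero temperature we show that a polynomially large $\beta$ is usually enough.

Let $E(N)$ be the lowest eigenvalue of $H_V$ with $N$ particles. Let $E_0$ be the minimum of $E(N)$, and $N(\mu)$ the smallest minimizer. Define the charge gap by $\gamma=\min_{N\ne N(\mu)}E(N)-E_0$. Part (i) below is an analogue of Wegner's estimate [17].

**Lemma 3.** *(i) For $\delta>0$,*

$$
\mathbb P[N(\mu+\delta)\ne N(\mu)]\le2|V|^2\delta/W,\qquad\mathbb P[\gamma<\delta]\le4|V|^2\delta/W .
$$

*(ii) $H_V$ has no eigenvalue in $(E_0,E_0+\gamma/2)$.*

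*(iii) Let $B>0$ and $\zeta=4^{|V|}e^{-\gamma B/4}$. Then*

$$
g_V(x,y)\le\sup_{\beta\le B,\ \tau}G_\beta(\tau)+4\zeta,
$$

*and $G_\beta(\tau)\le3\zeta$ for $B/2\le\tau\le\beta/2$.*

*Proof.* (i) The function $N(\mu)$ is nondecreasing, with integer values in $[0,2|V|]$. Shifting $\mu$ by $\delta$ is equivalent to shifting all $\epsilon_x$, which changes their joint law by at most $|V|\delta/W$ in total variation. Hence $\mathbb E[N(\mu+\delta)-N(\mu)]\le2|V|^2\delta/W$, which proves the first bound. If $\gamma<\delta$, another sector overtakes the minimizing one within a shift $\pm\delta$, so $N(\mu+\delta)\ne N(\mu-\delta)$. This proves the second.

(ii) Fix $H=H_V$ and let $\beta\to\infty$. The constants in this part may depend on $H$. For any two $X,X'$ among the $X_{uv}$ and real $|s|,|s'|\le1/10$, put

$$
f(s,s')={\rm Tr}\big(e^{sX}e^{-\beta H/2}e^{s'X'}e^{-\beta H/2}\big)\big/{\rm Tr}\,e^{-\beta H}.
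$$

Since $\|X\|,\|X'\|\le2$, Hölder's inequality gives $|f-1|\le e^{0.4}-1<1/2$.

By (5), $|\partial_s\partial_{s'}\ln f|$ is at most a pair correlation in this product. In that correlation the two factors $e^{-\beta H/2}$ act in sectors whose particle numbers differ by two. At least one of these sectors lies entirely at or above $E_0+\gamma$. Thus $\partial_s\partial_{s'}\ln f=O(e^{-\beta\gamma/2})$, uniformly in $s,s'$. Integration gives

$$
f(s,s')-f(s,0)f(0,s')=O(e^{-\beta\gamma/2}).
$$

The left side is the truncated correlation of $e^{sX}$ and $e^{s'X'}$ at time separation $\beta/2$.

In finite dimension, the span of the $e^{sX}$ with $|s|\le1/10$ contains all powers of $X$. Moreover $H$ is a linear combination of $1$, the $X_{uv}$ and the $X_{uu}^2$. By bilinearity, $\langle H;H\rangle=O(e^{-\beta\gamma/2})$. If $E_1$ is the first eigenvalue above $E_0$, this variance is at least a positive constant times $e^{-\beta(E_1-E_0)}$. Hence $E_1-E_0\ge\gamma/2$.

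(iii) Set $E_0=0$ and let $P$ be the ground-state projector. All the matrices in $G_\beta$ are real and symmetric, so $G_\beta(\tau)=G_\beta(\beta-\tau)$ and we may take $\tau\le\beta/2$. By (ii), $\|e^{-sH}-P\|_1\le\zeta$ for $s\ge B/2$. For every $\beta\ge B$, therefore, $G_\beta(\tau)$ is within $2\zeta$ of

$$
G_\infty(\tau)={\rm Tr}(P\phi_xe^{-\tau H}\phi_y)/{\rm Tr}P .
$$

For $\tau\le B/2$ this gives $G_\beta(\tau)\le G_B(\tau)+4\zeta$. For $\tau\ge B/2$ we have $|G_\infty(\tau)|\le e^{-\gamma\tau}\le\zeta$, because $\phi_y$ changes the particle number. ∎

The strength of the attraction enters through the estimate that starts the induction.

**Lemma 4.** *If $\beta J|V|^2\le10^{-6}$, then $G_\beta(\tau)\le e^{2-4|x-y|}$.*

*Proof.* Let $T$ be the whole hopping term. Replace it by $\lambda T$, and write $G_\beta(\tau)=Y(\lambda)/Z(\lambda)$, where $Z$ is the partition function. We first show that $Z(\lambda)\le e^2Z(0)$ for real $|\lambda|\le e^4$. If $|U|\le t$, this follows from $\|T\|\le6t|V|\le12J|V|$.

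If $|U|>t$, let $q_u$ project on single occupancy of site $u$. The hopping on a bond $\{u,v\}$ has norm at most $2t$, and has no matrix elements within the subspace $q_u=q_v=0$. Its expectation in a unit vector is therefore at most $4t\langle q_u+q_v\rangle^{1/2}$ in modulus. Summing over bonds gives, for any $a>0$,

$$
\lambda T\ge-6a\sum_uq_u-12|V|\lambda^2t^2/a .
$$

Choose $a=|U|/(12|V|)$. At $\lambda=0$ the sites are independent and $\langle q_u\rangle\le e^{-\beta|U|/2}$. Convexity of the exponential then gives $\langle e^{6a\beta q_u}\rangle\le1+1/|V|$. Since $t^2/|U|\le2J$,

$$
Z(\lambda)/Z(0)\le\exp\big(1+288\,e^8\beta J|V|^2\big)\le e^2 .
$$

For complex $\lambda$, use Hölder's inequality and the Schatten-norm bound $\|e^Q\|_p\le\|e^{(Q+Q^\dagger)/2}\|_p$ [18]. They give $|Y(\lambda)|\le Z({\rm Re}\,\lambda)$.

A term in the Dyson series of $Y$ vanishes by charge conservation unless its bonds connect $x$ to $y$. So $Y$ has a zero of order at least $|x-y|$ at the origin, and Schwarz's lemma gives $|Y(1)|\le e^{2-4|x-y|}Z(0)$. Finally $Z(1)\ge Z(0)$, because $Z$ is convex and $Z'(0)=0$. ∎

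We now pass to large distances. Let $\ell_0=\lceil C_1\ln K\rceil$, where $C_1\ge2^{10}$ is an absolute constant fixed below, and let $\ell_k=2^k\ell_0$. Define the balls $\Lambda_k(x)=\{u\in V:|u-x|<\ell_k\}$ and

$$
R_k(V,x)=\max\{g_{\Lambda_k(x)}(x,u):u\in V,\ |u-x|=\ell_k-1\},
$$

with $R_k=0$ if there is no such $u$. A ball has at most $\ell_k^4$ sites and meets at most $\ell_k^4/2$ bonds. Set

$$
s_k=\frac{12\ln\ell_0}{\ell_0(1+k/10)^2},\qquad\pi_k=e^{-3s_k\ell_k},\qquad B_k=\frac{\ell_k^{13}}{W\pi_k},\qquad\Gamma_k=\frac{K^6\ell_k^{104}}{\pi_k^{6}} .
$$

Note that $s_k\le1$. Since $\ln\ell_k\le(1+k/10)\ln\ell_0$,

$$
\sum_{k\ge1}\frac{5\ln\ell_k}{s_k\ell_k}\le\frac5{12}\sum_{k\ge1}\frac{(1+k/10)^3}{2^k}<0.8 . \tag{8}
$$

We fix $C_1$ so large that

$$
\sum_{k\ge1}\frac{\ln\Gamma_k}{\ell_k}=\frac{6\ln K}{\ell_0}+O\Big(\frac{\ln\ell_0}{\ell_0}\Big)\le0.1 . \tag{9}
$$

We then choose $C$ so that (2) implies $W\ge10^6J\ell_0^{57}$.

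Call $\Lambda_k(x)$ *nonresonant* if its charge gap is at least $W\pi_k/(4\ell_k^8)$. By Lemma 3(i), this fails with probability at most $\pi_k$. In a nonresonant ball, Lemma 3(iii) with $B=B_k$ has error $4\zeta\le e^{-3\ell_k}$.

For $\beta\le B_k$ we have $\beta t\le K\ell_k^{13}/\pi_k$, because $t/W\le K$. Any cut inside $\Lambda_k(x)$ therefore satisfies

$$
(2b\beta t\,\kappa)^2\le\ell_k^{26}\,(K\ell_k^{13}/\pi_k)^6=\Gamma_k . \tag{10}
$$

We claim that, for all $V$, $x$ and $\mu$,

$$
\mathbb E\,R_k(V,x)^{s_k}\le e^{-\alpha_ks_k\ell_k}, \tag{11}
$$

where

$$
\alpha_0=2,\qquad\alpha_k=\alpha_{k-1}-\frac{5\ln\ell_k}{s_k\ell_k}-\frac{\ln\Gamma_k}{\ell_k}.
$$

By (8) and (9), all $\alpha_k$ lie in $[1,2]$.

For $k=0$ we have $\pi_0=\ell_0^{-36}$, so $B_0J\ell_0^8=J\ell_0^{57}/W\le10^{-6}$. Lemmas 4 and 3(iii) give $R_0\le2e^{-3\ell_0}$ in a nonresonant ball. Thus $\mathbb ER_0^{s_0}\le3\pi_0\le e^{-2s_0\ell_0}$.

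For the step from $k$ to $k+1$, write $\Lambda=\Lambda_{k+1}(x)$, $\ell=\ell_{k+1}$ and $s=s_{k+1}$. Take $y\in\Lambda$ with $|x-y|=\ell-1$. Inside $\Lambda$, the balls of scale $k$ around $x$ and $y$ are disjoint. Cut all bonds that leave either of them.

Each of the two balls then conserves its own charge. Hence $S_0=0$, and only sites on the boundary of the ball around $x$ contribute to $\chi_0(x)$. This gives $\chi_0(x)\le2b\beta tR_k(\Lambda,x)$, and likewise for $y$. If $\Lambda$ is nonresonant, (6), (10) and Lemma 3(iii) yield

$$
g_\Lambda(x,y)\le\Gamma_{k+1}R_k(\Lambda,x)R_k(\Lambda,y)+e^{-3\ell}.
$$

The two factors $R_k$ are independent. Since $s\le s_k$, Jensen's inequality bounds the $s$th moment of each by $e^{-\alpha_ks\ell/2}$. There are at most $\ell^4$ choices of $y$, and $R_{k+1}\le1$ in the resonant case. Therefore

$$
\mathbb ER_{k+1}^s\le\ell^4\Gamma_{k+1}^se^{-\alpha_ks\ell}+2e^{-3s\ell}\le\ell^5\Gamma_{k+1}^se^{-\alpha_ks\ell}=e^{-\alpha_{k+1}s\ell}.
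$$

This proves (11). By Markov's inequality,

$$
\mathbb P[R_k>e^{-\ell_k/2}]\le e^{-s_k\ell_k/2},\qquad\text{where}\quad s_k\ell_k\ge c\,\ell_k/\ln^2\ell_k . \tag{12}
$$

*Proof of (a).* By enlarging $C'$ we may assume $r\ge\ell_0$. Suppose that, for every $k$ with $\ell_{k+1}>r$, the ball $\Lambda_{k+1}(x)$ is nonresonant and $R_k(V,x)\le e^{-\ell_k/2}$. Summing (12) and the $\pi_{k+1}$ shows that this event has the stated probability.

Put $g_k=g_{\Lambda_k(x)}(x,y)$ if $y\in\Lambda_k(x)$, and $g_k=0$ otherwise. In $\Lambda_{k+1}(x)$, cut the bonds leaving $\Lambda_k(x)$. Then $S_0\le g_k$, $\chi_0(x)\le2b\beta tR_k$ and $\chi_0(y)\le2b\beta t$. By (9), $\Gamma_{k+1}\le e^{\ell_k/5}$. Lemmas 2 and 3(iii) give

$$
\sqrt{g_{k+1}}\le\sqrt{g_k}+\sqrt{\Gamma_{k+1}R_k}+e^{-3\ell_k}\le\sqrt{g_k}+2e^{-0.15\,\ell_k}.
$$

Choose $j$ with $\ell_j\le|x-y|<2\ell_j$, so that $g_j=0$. Summing over $k\ge j$ until the ball exhausts $V$ gives

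$$
g_V(x,y)\le9e^{-0.3\,\ell_j}\le e^{-|x-y|/8}.
$$

The bound on density correlations follows from (5). ∎

*Proof of (b).* We may assume that $L$ is large. Put twists $\theta_1,\theta_2$ on two parallel planes of bonds at distance at least $L/3$. By gauge invariance $F$ depends only on $\theta_1+\theta_2$. Thus

$$
F''(0)=-\int_0^\beta\langle I_1(\tau);I_2\rangle\,d\tau,
$$

where each current $I_j$ is a sum of $L^2$ terms $it(X_{uv}-X_{vu})$. By (5), $|F''(0)|\le4t^2L^4\max\int_0^\beta G_\beta(\tau)\,d\tau$, with the maximum taken over endpoints $x,y$ of bonds in the two planes.

By (a) and Lemma 3(i), with the stated probability all these pairs have $g_V\le e^{-L/24}$, and $\gamma\ge We^{-L/60}$. Lemma 3(iii) with $B=2\tau$ gives $G_\beta(\tau)\le3\cdot4^{L^3}e^{-\gamma\tau/2}$ for $\tau\le\beta/2$. Using the symmetry about $\beta/2$ and splitting the integral at $\tau=8L^3/\gamma$, we find

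$$
\int_0^\beta G_\beta(\tau)\,d\tau\le\big(16L^3e^{-L/24}+12e^{-2L^3}\big)/\gamma .
$$

Hence $|F''(0)|=O(tL^7e^{-L/40})$, uniformly in $\beta$. ∎

*Proof of (c).* Let $\ell=\ell_k$ be the first scale with $\ell_k\ge\ln^2L$. Cover the interval $|\mu|\le W+6t+|U|$ by a grid of spacing $WL^{-8}$. It has $O(L^8)$ points. The lattice is empty at one end of the interval and full at the other.

We require three properties:

1. At each grid point, $R_k\le e^{-\ell/2}$ at every site. By (12), this fails with probability smaller than any power of $1/L$.
2. At each grid point, the whole lattice and all the balls $\Lambda_k(x)$ have $\gamma\ge WL^{-20}$. By Lemma 3(i), this fails with probability $O(L^{-6})$.
3. No two disjoint balls change their ground-state particle numbers in the same grid interval. By Lemma 3(i) and independence, this fails with probability $O\big(L^8L^6(\ell^8L^{-8})^2\big)=O(\ell^{16}L^{-2})$.

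For large $L$, all three hold with probability at least $1-1/L$.

Take $\beta=L^{24}/W$. By property 2 and Lemma 3(ii), the Gibbs states of the lattice and of the balls are within $2\cdot4^{L^3}e^{-L^4/2}$ of their ground states in trace norm. Cut the bonds leaving $\Lambda_k(x)$, and apply the second bound in (6) with property 1. At every grid point, the ground-state densities at $x$ in the lattice and in the ball then differ by at most $L^{O(1)}e^{-\ell/2}\le L^{-4}/2$.

Let the $N_j$ be the distinct values of $N(\mu)$ on the grid, and consider a grid interval in which $N_j$ changes to $N_{j+1}$. A ball whose particle number stays the same keeps its ground state, so $|\delta\rho|\le L^{-4}$ at its center. By property 3, the centers of all the other balls lie within distance $2\ell$ of one another. They form a set of $n=O(\ln^6L)$ sites, which carries all but at most $1/L$ of the added charge. Hence $N_{j+1}-N_j\le2n+1$, and the Cauchy–Schwarz inequality gives $\xi\le4n$. ∎

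The scale in (2) has a familiar heuristic explanation. A tightly bound pair moves through a virtual broken-pair state, with amplitude $2t^2/|U|$, in the random potential $2\epsilon_x$. Its mass grows with $|U|$ without bound, so the factor of two proposed in Ref. [3] does not describe strong coupling. The theorem shows that the single-pair scale of Ref. [4] bounds the critical disorder at every density, up to the logarithmic factor.

The result has three limitations. The exponent 57 and the constant $C$ are far from optimal, so (2) does not test the numerical value $W_c\approx6t$ at $U=-4t$. We do not prove superconductivity at any $W>0$, and so obtain no matching lower bound on $W_c$. Part (c) also allows a step to add several pairs in the same small region.

In conclusion, sufficiently strong attraction makes the three-dimensional Hubbard model insulating at any nonzero disorder, and the critical disorder is at most of order $(t^2/|U|)\ln^{57}(|U|/t)$ as $|U|/t\to\infty$. Two recent preprints, which the proof does not use, describe the neighboring regimes. According to Ref. [19], the model at $U=0$ has an interval of absolutely continuous spectrum for small $W$. At such $W$, attraction alone therefore turns a system with extended states into an insulator. According to Ref. [11], the clean half-filled model has pair long-range order at large $|U|$. The disorder needed to destroy that order tends to zero as the attraction grows.

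---

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] P. W. Anderson, J. Phys. Chem. Solids **11**, 26 (1959).

[3] B. Srinivasan, G. Benenti and D. L. Shepelyansky, arXiv:cond-mat/0203508.

[4] F. Stellin and G. Orso, arXiv:2004.03506; arXiv:2012.01103.

[5] M. Ma and P. A. Lee, Phys. Rev. B **32**, 5658 (1985); M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).

[6] M. Aizenman and S. Warzel, Commun. Math. Phys. **290**, 903 (2009); V. Chulaevsky and Y. Suhov, Math. Phys. Anal. Geom. **12**, 117 (2009).

[7] V. Mastropietro, arXiv:1604.08264; V. Beaud and S. Warzel, arXiv:1703.02465; A. Elgart and A. Klein, arXiv:2210.14873.

[8] R. Matos and J. Schenker, arXiv:1906.10800.

[9] M. Campanino, A. Klein and J. F. Perez, Commun. Math. Phys. **135**, 499 (1991); A. Klein and J. F. Perez, Commun. Math. Phys. **147**, 241 (1992).

[10] C. Rayudu, T. Misawa, A. Zhao and J. Takahashi, *Lee–Yang theorem for fermions*, arXiv:2609.23942. That paper also proves a spectral gap in a nonzero field, following C. Rayudu and J. Takahashi, arXiv:2607.10765; see also S. Bravyi, D. Gosset, Y. Liu and B. Wong, arXiv:2607.14401.

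[11] A. Mishra and A. Senthilkumar, *Néel order at strong coupling in the half-filled Hubbard model*, arXiv:2612.23527, Corollary 1.8 and Lemma 2.3.

[12] B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, Commun. Math. Phys. **77**, 127 (1980).

[13] J. Fröhlich and T. Spencer, Commun. Math. Phys. **88**, 151 (1983); M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).

[14] L. Wang, Y.-H. Liu, M. Iazzi, M. Troyer and G. Harcos, Phys. Rev. Lett. **115**, 250601 (2015).

[15] E. H. Lieb and A. D. Sokal, Commun. Math. Phys. **80**, 153 (1981).

[16] B. Ya. Levin, *Distribution of Zeros of Entire Functions* (AMS, Providence, 1980), Chap. VII.

[17] F. Wegner, Z. Phys. B **44**, 9 (1981).

[18] R. Bhatia, *Matrix Analysis* (Springer, New York, 1997), Sec. IX.3.

[19] OpenAI, *Absolutely Continuous Spectrum for Weak-Disorder Anderson Models in Dimensions at Least Three*, preprint (September 2026), github.com/openai/math.
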